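\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defin}{Definition}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\id}{\mathrm{id}}

\title{On the minimality of group and semigroup actions on the circle which are almost commutative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study actions on the circle by maps whose derivatives have bounded variation. Duminy proved that a group generated by maps close to rotations has no minimal Cantor set, provided that one generator has finitely many periodic points. We remove this proviso, and show that it suffices for the commutators of the generators to be $C^1$-close to the identity, in terms of a bound on the variation. We also show that every minimal set of a semigroup generated close to rotations is a finite set, a finite union of intervals, or the circle.
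\end{abstract}

\section{Introduction}

A basic problem about group and semigroup actions in dimension one is to determine the shape of their minimal sets, that is, of the minimal non-empty closed invariant sets. For groups the problem comes from codimension one foliations. For semigroups (iterated function systems) it comes from partially hyperbolic skew products. By Denjoy's theorem, a single $C^2$ diffeomorphism of the circle has no minimal Cantor set. Schottky groups show that, with several generators, regularity alone does not suffice. One expects, however, that Denjoy's conclusion survives near the commutative actions.

To state what is known, let $\cP$ be the class of orientation preserving circle homeomorphisms $f$ for which $\log Df$ has finite total variation $V(f)$ (see Section~\ref{ss.class}). It contains the $C^2$ diffeomorphisms and the piecewise linear maps, and $V(f)=0$ only for rotations. The following theorem dates from the end of the seventies; see \cite{N1} and \cite[Theorem 3.3.1]{N2}.

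\begin{prop}[Duminy]\label{p.dum}
There is $V_0>0$ such that a group generated by diffeomorphisms with $V(f)<V_0$, one of which has finitely many periodic points, has no minimal Cantor set.
\end{prop}

Navas \cite[Section 3.3]{N2} suggests that the hypothesis on periodic points is superfluous. It is automatic for a real-analytic map of infinite order; analytic groups generated near the identity were studied by Ghys \cite{G}. For semigroups, Barrientos and Raibekas \cite[Theorem C]{BR} excluded minimal Cantor sets for two generators close to rotations which have periodic points, but none in common. In the negative direction, Shinohara \cite{S} showed that the interval version of Duminy's result fails for semigroups which are only $C^1$-close to the identity.

In this article we treat arbitrary families of generators, finite or infinite, with no assumption on periodic points. The commutator $[f,g]=f^{-1}g^{-1}fg$ has a canonical lift $c$ to $\R$, and we put $d_{C^1}([f,g])=\sup|c(x)-x|+\sup|Dc(x)-1|$.

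\begin{thm}\label{t.group}
For every $V>0$ there is $\eta>0$ with the following property. Let $\Gamma$ be the group generated by a family $S\subset\cP$ such that
\begin{equation}\label{e.hyp}
V(f)\le V\quad\text{and}\quad d_{C^1}([f,g])\le\eta\qquad\text{for all } f,g\in S .
\end{equation}
\begin{enumerate}
\item Either $\Gamma$ has a finite orbit, or every orbit is dense.
\item Suppose that $S$ is a finite family of $C^1$ diffeomorphisms and that $\Gamma$ preserves no probability measure. Then for every point $x$ there is $\gamma\in\Gamma$ with $D\gamma(x)>1$. The action remains minimal under $C^1$-small perturbations of $S$, and it is Lebesgue ergodic if the generators are $C^2$.
\end{enumerate}
\end{thm}

If $Df$ and $Dg$ are uniformly close to $1$, then $d_{C^1}([f,g])$ is small. Thus we obtain the following.

\begin{cor}
Proposition \ref{p.dum} holds without the hypothesis on periodic points. More generally, there is no minimal Cantor set for a group whose generators satisfy $V(f)\le V$ and are $C^1$-close enough to rotations in terms of $V$. The same holds for every family which is $C^2$-close enough to a given finite family of commuting $C^2$ diffeomorphisms.
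\end{cor}

For semigroups we determine all the possible shapes.

\begin{thm}\label{t.semi}
There is $\varepsilon>0$ with the following property. If $S\subset\cP$ and $V(f)\le\varepsilon$ for all $f\in S$, then every minimal set of the semigroup generated by $S$ is a finite set, a finite union of disjoint closed intervals, or the circle. Each generator induces a permutation of its connected components.
\end{thm}

We add some words on the hypotheses. Theorem \ref{t.group} contains the statements of both Denjoy and Duminy. It says that a group with a minimal Cantor set is non-commutative by a definite amount, and in this sense it is a non-linear counterpart of J\o rgensen's inequality \cite{J}. The constant $\eta$ must depend on $V$ (Example \ref{x.group}). The analogue of Theorem \ref{t.group} for semigroups is false, and in Theorem \ref{t.semi} one cannot use $C^{1+\alpha}$-closeness for any $\alpha<1$, even within a $C^2$-bounded set (Example \ref{x.semi}). We do not try to optimize $\eta$ or $\varepsilon$.

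The analytic input is Duminy's estimate (Lemmas \ref{l.transport} and \ref{l.dum}). It needs a map of controlled distortion which carries a fixed point of another map into an adjacent basin. When the basins are tiny, only very long words can do this. We therefore argue in the opposite direction, and build a finite invariant structure by adding one generator at a time. The main point is to do so with constants that do not deteriorate.

\medskip
{\bf Contents} \quad Section 2 contains definitions, Duminy's estimate and the examples. In Section 3 we reduce Theorems \ref{t.group}(1) and \ref{t.semi} to three propositions. Section 4 provides auxiliary constructions and proves one of the three. The other two are proved in Sections 5 and 6. In Section 7 we prove Theorem \ref{t.group}(2).

\section{Preliminaries}

\subsection{The class $\cP$}\label{ss.class}

We work with lifts. Thus $\cP$ is the group of homeomorphisms $f(x)=f(0)+\int_0^xe^{u}$ of $\R$ which commute with $x\mapsto x+1$, where $u=\log Df$ is right continuous and of locally bounded variation. Let $\nu_f=|du|$ be the variation measure, so that $V(f)=\nu_f([0,1))$. We have
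\[
\nu_{fg}(E)\le\nu_g(E)+\nu_f(g(E)),\qquad \nu_{f^{-1}}(f(E))=\nu_f(E),\qquad |\log Df|\le V(f).
\]
For intervals $J\subset I$ we have the distortion estimate
\begin{equation}\label{e.dist}
e^{-\nu_f(\mathrm{int}\,I)}\frac{|J|}{|I|}\le\frac{|f(J)|}{|f(I)|}\le e^{\nu_f(\mathrm{int}\,I)}\frac{|J|}{|I|}.
\end{equation}
If $f$ has two fixed points in $\overline I$, then $|\log Df|\le\nu_f(\mathrm{int}\,I)$ on $\mathrm{int}\,I$.

We write $\tau(f)$ for the translation number. Denjoy's theorem holds in $\cP$: if $\tau(f)$ is irrational, every orbit of $f$ is dense in the circle \cite[Chapter VI]{H}. A \emph{word in $S$} is a composition of elements of $S$ and integer translations. An orbit is called finite if it is finite modulo $1$. Each statement below has a mirror image under $x\mapsto-x$, which we use freely.

\subsection{Gaps, blocks and necklaces}

Until the end of Section 6, $M$ is a closed set with $\emptyset\ne M\ne\R$ and $M+1=M$. The components of $M$ are called \emph{blocks}, and those of $\R\setminus M$ \emph{gaps}. Put
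\[
\cP_M=\{f\in\cP\mid f(M)\subset M\},\qquad \cG_M=\{f\in\cP\mid f(M)=M\}.
\]
A map in $\cP_M$ sends each block into a block, and its inverse sends each gap into a gap. (So the gaps play the role of the hiding regions of \cite{S}.) Let $\ell(z)$ be the length of the gap containing $z$, with $\ell=0$ on $M$. The \emph{porosity} $\pi(\Delta)$ of a bounded interval $\Delta$ is the supremum of $|J|/|\Delta|$ over the intervals $J\subset\Delta\setminus M$.

\begin{defin}
A \emph{necklace} of order $N$ for $S\subset\cP_M$ is an increasing sequence of distinct blocks $(K_i)_{i\in\Z}$ with $K_{i+N}=K_i+1$, such that for each $s\in S$ there is an integer $n(s)$ with $s(K_i)\subset K_{i+n(s)}$ for all $i$.
\end{defin}

Then $\tau(s)=n(s)/N$. Passing to a subsequence $(K_{di})$, we always assume that the $n(s)$ generate $\Z/N\Z$. Thus $N$ is the least common denominator of the $\tau(s)$, and the words in $S$ act transitively on the indices. In particular, either all the $K_i$ are points or none is.

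\begin{lem}\label{l.recog}
Consider a non-empty set of blocks which is invariant under integer translations and finite modulo them. If each $s\in S$ induces a surjection of this set onto itself, then it is a necklace.
\end{lem}

\begin{proof}
Number the blocks in increasing order. The induced map of $\Z$ is non-decreasing, commutes with $i\mapsto i+N$, and is bijective modulo $N$. So it is a shift.
\end{proof}

\subsection{Duminy's estimate}

The next two lemmas are Duminy's argument (see \cite{N1,BR}), written in terms of gaps.

\begin{lem}\label{l.transport}
Let $B\in\cP_M$, $B(e)=e$ and $x<e$. Suppose that $\nu_B((x,e))\le L$ and $0<B(z)-z\le\kappa(e-z)$ on $[x,e)$, where $\kappa\le1/2$. Put $\Delta=[x,B(x))$. If $y\in\{x,B(x)\}$ belongs to $M$, then
\[
\ell(z)\le 2\exp(L)\,\kappa\,\pi(\Delta)\,(e-z)\qquad\text{for all }z\in[y,e).
\]
\end{lem}

\begin{proof}
The point $z$, together with its gap, lies in some $B^n(\Delta)$ whose endpoints are in $M$. The iterates of $\Delta$ are disjoint, so $\nu_{B^n}(\mathrm{int}\,\Delta)\le L$. Pulling the gap back gives $\ell(z)\le\exp(L)\pi(\Delta)|B^n(\Delta)|$. Finally, $|B^n(\Delta)|\le\kappa(e-z+|B^n(\Delta)|)$.
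\end{proof}

\begin{lem}\label{l.dum}
Let $B,G\in\cP_M$ satisfy $|\log DB|,|\log DG|\le L$, and let $2e^{5L}\kappa<1$. Suppose that $a\in M$, $B(a)=a$, $c=G(a)>a$, $\nu_B((a,c))\le L$, and $0<z-B(z)\le\kappa(z-a)$ on $(a,c]$. Then $\ell=0$ on $(a,c]$, that is, $[a,c]\subset M$.
\end{lem}

\begin{proof}
Put $\Delta=(B(c),c]$. By Lemma \ref{l.transport}, $\ell(z)\le2e^L\kappa\pi(\Delta)(z-a)$ on $(a,c]$. We have $(BG)^{-1}(\Delta)=(a,y]$ with $y-a\le e^{2L}|\Delta|\le c-a$. Pulling back a gap $J\subset\Delta$ by $BG$, we get
\[
e^{-2L}|J|\le2e^L\kappa\,\pi(\Delta)\,e^{2L}|\Delta|.
\]
Hence $\pi(\Delta)\le2e^{5L}\kappa\,\pi(\Delta)$, and $\pi(\Delta)=0$.
\end{proof}

\begin{lem}\label{l.short}
Let $B,G\in\cP_M$ satisfy $|DB-1|,|DG-1|\le10^{-3}$ and $G>\id$. Let $(a,b)$ be a bounded component of $\{B<\id\}$ with $\nu_B((a,\min\{b,G(a)\}))\le1$. Then $b\le G(a)$.
\end{lem}

\begin{proof}
Suppose $G(a)<b$. Iterating by $G$ a point of $M$ to the left of $a$, we see that $M$ meets $(a,G(a)]$. Iterating by $B$, we get $a\in M$. Lemma \ref{l.dum} with $L=1$ gives $[a,G(a)]\subset M$. Then $[a,\infty)\subset M$, so $M=\R$, a contradiction.
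\end{proof}

\subsection{Some examples}

Let $b$ be a $C^\infty$ diffeomorphism of $[0,1]$ which is the identity near the endpoints, and put $b_t=\id+t(b-\id)$. On the circle $\R/(m+2)\Z$ define $h(y)=y+1$ for $y\in[m,m+2]$, and
\[
h(i+x)=i+1+b_{(i+1)/m}\circ b_{i/m}^{-1}(x)\qquad(0\le i<m,\ x\in[0,1]).
\]
Then $h^{m+2}$ acts as $b$ on each of $[m,m+1]$ and $[m+1,m+2]$, and $h$ is $O(1/m)$-close to $y\mapsto y+1$ in the $C^2$ norm. After we rescale the circle to length one, $h$ stays $C^2$-bounded and tends to the identity in $C^1$ as $m\to\infty$. It therefore tends to the identity in $C^{1+\alpha}$ for every $\alpha<1$.

\begin{example}\label{x.semi}\normalfont
Let $b$ fix $1/2$ and have slope $1/3$ near it. Let $\chi$ be a bump function in $(0,1)$ equal to $1$ near $1/2$. Define $\tilde h(m+x)=m+1+x+\chi(x)/m$ for $x\in[0,1]$, and $\tilde h=h$ elsewhere. Then $\tilde h$ has the same convergence properties as $h$. Near $m+1/2$, the first return maps of the semigroup generated by $h$ and $\tilde h$ are $b(x)$ and $b(x+1/m)$. These are affine, of slope $1/3$, with distinct fixed points. So the semigroup has a minimal Cantor set.
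\end{example}

\begin{example}\label{x.group}\normalfont
Let $f$ be a $C^\infty$ diffeomorphism of $\R/\Z$, as close to the identity as we wish, with $f>\id$ on $(-1/4,1/4)$ and $f=\id$ elsewhere. In this interval take open intervals $U,U',J$ whose $f$-iterates are all disjoint, with points $u\in U$, $u'\in U'$ such that $u'<0<u$. Choose $b$ with $b>\id$ on $Y=(u,1+u')$, $b=\id$ elsewhere, and $b(Y\setminus U)\subset1+U'$. Modulo $1$, every non-zero power of $b$ sends $Y\setminus(U\cup U')$ into $U\cup U'$. Every non-zero power of $f$ sends $U\cup U'$ off $U\cup U'\cup J$. By ping-pong, the $\langle f,b\rangle$-orbit of a point of $J$ meets $J$ only once.

Let $f_m$ be a copy of $f$ on $\R/(m+2)\Z$, supported around $m+1$. Consider the covering of $\R/\Z$ given by $i+x\mapsto b_{i/m}^{-1}(x)$ for $i<m$, and by $i+x\mapsto x$ for $i=m,m+1$. It sends $\langle f_m,h\rangle$-orbits into $\langle f,b\rangle$-orbits, so $\langle f_m,h\rangle$ is not minimal. It has no finite orbit, because every $h$-orbit meets $[m+1/2,m+3/2]$, where no point is periodic for both $f_m$ and $h$. Hence there are groups with a minimal Cantor set generated by two $C^\infty$ diffeomorphisms arbitrarily $C^1$-close to the identity.
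\end{example}

\section{Strategy for the proof: Amalgamation}

\subsection{Strategy}

We show that a proper closed invariant set always contains a necklace. One map has a necklace by Denjoy's theorem, so the problem is to amalgamate two necklaces. On a necklace the action factors through a finite cyclic group. A spanning argument in this group lets us travel from any block to any other with distortion $O(V)$, whatever the order of the necklace and the number of generators. Thus the mere existence of a necklace gives the estimates needed for the next step, and no constant is carried through the induction.

For groups, we then find a point which avoids the supports of all the relevant conjugates of commutators. For semigroups commutators are not available. Instead we attach a sign to each short word, and show that signs behave as they would in an abelian group.

\subsection{Three propositions}

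\begin{prop}\label{p.group}
For every $V$ there is $\eta>0$ such that the following holds. Let $M$ be nowhere dense and let $S\cup\{g\}\subset\cG_M$ satisfy \eqref{e.hyp}. If $S$ has a necklace, then so does $S\cup\{g\}$.
\end{prop}

\begin{prop}\label{p.semi}
There is $\varepsilon\in(0,10^{-3}]$ such that the following holds. Let $S_1,S_2\subset\cP_M$ consist of maps with $V(s)\le\varepsilon$. If $S_1$ and $S_2$ have necklaces, then so does $S_1\cup S_2$.
\end{prop}

\begin{prop}\label{p.inf}
Let $S\subset\cP_M$ consist of maps with $V(s)\le V$. Suppose that $V\le10^{-3}$ or that $M$ is nowhere dense. If every finite subfamily of $S$ has a necklace, then so does $S$.
\end{prop}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems \ref{t.group}(1) and \ref{t.semi}]
In Theorem \ref{t.group}, suppose that the action is not minimal. Let $M$ be the lift of the boundary of a non-empty proper closed invariant set. It is invariant and nowhere dense. In Theorem \ref{t.semi}, let $M$ be the lift of a minimal set other than the circle.

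By Denjoy's theorem each generator has rational translation number. So it has a periodic orbit in $M$, and by Lemma \ref{l.recog} the blocks meeting this orbit form a necklace. By induction, using Proposition \ref{p.group} or \ref{p.semi}, every finite subfamily of $S$ has a necklace. By Proposition \ref{p.inf}, so does $S$. In Theorem \ref{t.group} the blocks are points, and we get a finite orbit. In Theorem \ref{t.semi} the union of the necklace is closed and invariant, so it is equal to $M$.
\end{proof}

\section{Auxiliary constructions}

\subsection{Rulers}

Let $(K_i)$ be a necklace of order $N$ for a family $S$ with $V(s)\le V$ for all $s\in S$. Let $W_i$ be the convex hull of $K_i\cup K_{i+2}$, so that $s(W_i)\subset W_{i+n(s)}$.

\begin{lem}\label{l.path}
For all $i,k\in\Z$ there is a word $w_{i,k}$ in $S$ with translation number $k/N$ and $\nu_{w_{i,k}}(W_i)\le6V$.
\end{lem}

\begin{proof}
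On $\Z/N\Z$ draw, for each $s$ and $i$, an arrow $i\to i+n(s)$ of weight $\nu_s(W_i)$. A point lies in at most three of the $W_i$, so the arrows of a given $s$ have total weight at most $3V$.

Choose $s_1,\dots,s_m\in S$ such that the subgroups $H_j=\langle n(s_1),\dots,n(s_j)\rangle$ increase strictly from $H_0=0$ to $H_m=\Z/N\Z$. For each $j$ and each coset of $H_{j-1}$, select the lightest $s_j$-arrow starting in that coset. The selected arrows have total weight at most
\[
\sum_j\frac{3V}{|H_{j-1}|}\le\sum_j\frac{3V}{2^{j-1}}\le6V .
\]
The cosets of $H_{j-1}$ inside a coset of $H_j$ are cyclically permuted by $s_j$. So, by induction on $j$, any two points in a coset of $H_j$ are joined by a directed path of selected arrows. Take such a path from $i$ to $i+k$ without repetitions, and compose its word with a suitable integer translation.
\end{proof}

Let $x_i$ be the midpoint of $K_i$. We call the $x_i$ \emph{marks} and the intervals $I_i=[x_i,x_{i+1})$ \emph{cells}. Together with the maps $t_k$ of the next lemma they form a \emph{ruler}.

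\begin{lem}\label{l.ruler}
Suppose that $V\le10^{-3}$ or that the $K_i$ are points. There are maps $t_k\in\cP_M$ $(k\in\Z)$ with $t_k(x_i)=x_{i+k}$, $t_0=\id$ and $t_{k+N}=t_k+1$, such that
\[
\nu_{t_k}(I_i)\le C_0V,\qquad \bigl|\log(|I_{i+1}|/|I_i|)\bigr|\le C_0V,\qquad|\log Dt_{\pm1}|\le C_0V,
\]
where $C_0$ is an absolute constant. On each gap, $t_k^{-1}$ agrees with some $w_{i,k}^{-1}$. If the $K_i$ are points, then $t_k=w_{i,k}$ on $I_i$.
\end{lem}

\begin{proof}
We may take $w_{i,0}=\id$, $w_{i+N,k}=w_{i,k}$ and $w_{i,k+N}=w_{i,k}+1$. Fix $w=w_{i,k}$. We first correct $w$ to a map $\tilde w$ which sends $x_j$ to $x_{j+k}$ for $j=i,i+1,i+2$. If the blocks are points, take $\tilde w=w$.

Otherwise put $\bar w=w_{i+k,-k}$. The map $\bar ww$ sends each $K_j$ into itself, so it has two fixed points in $W_i$, and $D(\bar ww)\ge e^{-12V}$ inside $W_i$. For the three values of $j$, we obtain
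\[
\frac{|w(K_j)|}{|K_{j+k}|}\ge e^{-6V}\frac{|\bar ww(K_j)|}{|\bar w(K_{j+k})|}\ge e^{-18V}.
\]
So $w(x_j)$ cuts $K_{j+k}$ into two parts, each of length at least $\frac12e^{-24V}|K_{j+k}|$. Let $\psi$ map these parts affinely onto the two halves of $K_{j+k}$, and be the identity outside the three blocks. Then $\psi$ preserves $M$ and has slopes $1+O(V)$. Take $\tilde w=\psi w$.

In both cases $\log D\tilde w$ has variation $O(V)$ on $(x_i,x_{i+2})$. On this interval it is therefore within $O(V)$ of both $\log(|I_{i+k}|/|I_i|)$ and $\log(|I_{i+k+1}|/|I_{i+1}|)$. Define $t_k=\tilde w$ on $I_i$. By the last observation, the jumps of $\log Dt_k$ at the marks are $O(V)$. It also shows that the numbers $\log(|I_{i+1}|/|I_i|)$ differ from each other by $O(V)$. Their sum over a period is zero, so each is $O(V)$. The bound on $Dt_{\pm1}$ follows.
\end{proof}

\subsection{Infinite families}

\begin{proof}[Proof of Proposition \ref{p.inf}]
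For a finite $F\subset S$, let $N(F)$ be the order of its necklaces. We claim that $N(F)$ is bounded. If not, take $F_1\subset F_2\subset\cdots$ with $N(F_m)$ strictly increasing, and fix a gap $J$. By Lemma \ref{l.ruler} there is a word $w_m$ in $F_m$ with $\tau(w_m)=1/N(F_m)$, such that $w_m^{-1}(J)$ has length at least $e^{-C_0V}|J|$ and lies within distance $2$ of $J$. For $m<m'$, the words $w_m$ and $w_{m'}$ shift the necklace of $F_{m'}$ by different amounts. So the intervals $w_m^{-1}(J)$ are pairwise disjoint, which is impossible.

Thus $N(F)$ takes a constant value $N$ for all large $F$. Consider the sequences $(Y_i)_{i\in\Z}$ of compact, possibly degenerate, intervals in $M$ with $Y_{i+N}=Y_i+1$ and $Y_0,\dots,Y_{N-1}\subset[-1,3]$. They form a compact space. For each $s$, the condition that $s(Y_i)\subset Y_{i+N\tau(s)}$ for all $i$ is closed. Any finite number of these conditions can be met, so all can. The blocks containing the $Y_i$ then form a necklace, by Lemma \ref{l.recog}.
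\end{proof}

\subsection{A common invariant block}

The next proof follows a chain of attracting fixed points. For two maps, such chains appear in \cite[Section 3]{BR}.

\begin{lem}\label{l.common}
Let $\cB\subset\cP_M$ and $4e^L\kappa\le1$. Suppose that each $B\in\cB$ has a fixed point, that $|DB-1|\le\kappa$, and that $\nu_B(T)\le L$ for each component $T$ of $\{B\ne\id\}$. Then:
\begin{enumerate}
\item there is a compact forward $\cB$-invariant interval which meets $M$;
\item every such interval contains a compact forward $\cB$-invariant interval, possibly a point, which lies in $M$.
\end{enumerate}
\end{lem}

\begin{proof}
A point of $M$ is a \emph{right barrier} if no $B\in\cB$ moves it to the right. Left barriers are defined symmetrically. Both kinds form closed sets. If $b\in M$ and $B(b)>b$, let $e_B(b)$ be the next fixed point of $B$; it lies in $M\cap(b,b+1]$. Let $\theta(b)$ be the least $\theta\ge0$ such that
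\[
\ell(z)\le\theta\,(e_B(b)-z)\quad\text{whenever } B\in\cB,\ B(b)>b,\ z\in[b,e_B(b)).
\]
By Lemma \ref{l.transport}, $\theta(b)\le1/2$. Define
\[
Z(b)=\{c\in M\mid c\ge b,\ \theta(c)\le\theta(b),\ \ell(z)\le\theta(b)(c-z)\text{ on }[b,c]\}.
\]
This set contains $b$. It is closed under increasing limits, because $c_n\uparrow c$ and $B(c)>c$ imply $e_B(c_n)=e_B(c)$ for large $n$.

We claim that if $c\in Z(b)$ and $B(c)>c$, then $c'=e_B(c)\in Z(b)$. The bound $\ell(z)\le\theta(b)(c'-z)$ on $[b,c']$ is immediate. To bound $\theta(c')$, let $B'(c')>c'$. If $B'(c)>c'$, then $e_{B'}(c')=e_{B'}(c)$, and we use $\theta(c)\le\theta(b)$. Otherwise $[B'^{-1}(c'),c')$ lies in $[b,c']$ and has porosity at most $\theta(b)$. Then Lemma \ref{l.transport} gives the required inequality, even with $\theta(b)/2$. This proves the claim.

(1) Suppose that there is no right barrier, and let $b\in M$. By the claim, $c=\max(Z(b)\cap[b,b+2])$ exceeds $b+1$. So $\ell\le2\theta(b)$ on $[b,b+1]$, hence everywhere. If $B(c)>c$, then $B^{-1}(c)>c-1>b$, and Lemma \ref{l.transport} gives $\theta(c)\le\theta(b)/2$ as above. Repeating this, we get $\ell=0$, a contradiction. So there is a right barrier $q$, and likewise a left barrier $p$. By periodicity we may take $p\le q$, and then $[p,q]$ is invariant.

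(2) Let $X$ be such an interval. Then $\min(X\cap M)$ is a left barrier and $\max(X\cap M)$ is a right barrier. Let $q$ be the first right barrier in $X$, and $p$ the last left barrier with $p\le q$. The interval $[p,q]\subset X$ is invariant. Suppose $p<q$. Since $[p,q)$ has no right barrier, the claim gives $\max(Z(p)\cap[p,q])=q$. Thus
\[
\ell(z)\le\theta(p)(q-z)\quad\text{on }[p,q].
\]
If $B(q)<q$, then $(B(q),q]\subset[p,q]$ has porosity at most $\theta(p)$. Lemma \ref{l.transport} gives $\theta'(q)\le\theta(p)/2$, where $\theta'$ is the mirror image of $\theta$. Symmetrically, $\theta(p)\le\theta'(q)/2$. Hence $\theta(p)=0$ and $[p,q]\subset M$.
\end{proof}

\section{Amalgamation for groups}\label{s.group}

We prove Proposition \ref{p.group}. Here the blocks are points, a necklace is a finite orbit, and the maps of a ruler lie in $\cG_M$. The letter $C$ denotes constants depending only on $V$, and $\eta$ is small in terms of $V$.

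\subsection{Commutators have fixed points}

\begin{lem}\label{l.fix}
If $f,g\in\cG_M$ satisfy \eqref{e.hyp}, then $c=[f,g]$ has a fixed point.
\end{lem}

\begin{proof}
Suppose not. Exchanging $f$ and $g$ if necessary, we have $c>\id$. The function $\rho=c-\id$ is $\eta$-Lipschitz and $0<\rho\le\eta$. We use the metric $d(x,y)=|\int_x^ydt/\rho(t)|$, for which $1/2\le d(x,c(x))\le2$. Note that $M$ meets every interval $[x,c(x)]$.

\emph{Step 1: the size of gaps.} Let $x,y\in M$ with $y\le x<y+1$, and let $c^m(y)\le x<c^{m+1}(y)$. For a gap $J\subset[y,c(y)]$, one of $c^m(J)$ and $c^{m+1}(J)$ lies in $[x,c(x)]$. By disjointness of the iterates of $(y,c(y))$, both $c^m$ and $c^{m+1}$ have variation at most $2V(c)\le8V$ on this interval. They map it onto intervals of length at least $\rho(x)/2$. Hence $\pi([x,c(x)])\ge\pi([y,c(y)])/C$. Let $\theta>0$ be the supremum of these porosities. We obtain:
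\begin{itemize}
\item[(a)] every gap $J$ satisfies $|J|\le2\theta\rho(z)$ for $z\in J$;
\item[(b)] for $x\in M$, the interval $[x,c(x)]$ contains a gap of length at least $\theta\rho(x)/C$.
\end{itemize}

\emph{Step 2: a power of $f$ has bounded displacement.} By Denjoy's theorem $\tau(f)=p/q$, which we write in lowest terms. Put $\beta=f^q-p$. We show that
\begin{equation}\label{e.beta}
d(y,\beta(y))\le C\qquad(y\in M).
\end{equation}
Let $y$ lie in a component $(a,b)$ of $\{\beta<\id\}$; the other sign is symmetric. Then $a\in M$. The first $q$ iterates of $(a,b)$ by $f$ are disjoint modulo $1$. So $\nu_\beta((a,b))\le V$, and $|\log D\beta|\le V$ on $(a,b)$. If $y\le c(a)$, then \eqref{e.beta} is clear.

Otherwise put $\Delta=[\beta(y),y]$. The gap $J\subset[a,c(a)]$ given by (b) lies in some $\beta^m(\Delta)$ with $m\ge0$. Since $\beta^{m+1}(y)\le c(a)$, we have $|\beta^m(\Delta)|\le\beta^m(y)-a\le e^V\rho(a)$. By \eqref{e.dist}, the gap $\beta^{-m}(J)\subset\Delta$ has length at least $\theta|\Delta|/C$. By (a), $\rho\ge|\Delta|/C$ at some point of $\Delta$. As $\rho$ is $\eta$-Lipschitz, $\rho\ge|\Delta|/(2C)$ on all of $\Delta$. This gives \eqref{e.beta}.

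\emph{Step 3: derivatives in the metric $d$.} Let $n$ be an integer, to be chosen in terms of $V$. The constants $C$ will not depend on $n$, but $\eta$ is small in terms of $n$. For $\gamma=g^i$ with $|i|\le n$, let $\sigma_\gamma(x)=D\gamma(x)\rho(x)/\rho(\gamma(x))$ be the derivative in the metric $d$. We claim that
\begin{equation}\label{e.sigma}
\sigma_\gamma(x)\le Ce^{\nu},\qquad\text{where }\nu=\nu_\gamma([x,x+3\eta])\le nV .
\end{equation}
By (b) there is a gap $J\subset[x,x+3\rho(x)]$ with $|J|\ge\theta\rho(x)/C$. Suppose first that $\sigma_\gamma(x)\le\eta^{-1/2}$. Then $\gamma(J)$ lies within $3e^{nV}\eta^{-1/2}\rho(\gamma(x))$ of $\gamma(x)$, so $\rho\le2\rho(\gamma(x))$ on it. By (a),
\[
e^{-\nu}D\gamma(x)\,\theta\rho(x)/C\le|\gamma(J)|\le4\theta\rho(\gamma(x)),
\]
which is \eqref{e.sigma}. In particular $\sigma_\gamma$ omits the interval $(Ce^{nV},\eta^{-1/2}]$. Now $\sigma_\gamma\le1$ somewhere, since $\gamma$ preserves the $d$-length of a period, and the jumps of $\log\sigma_\gamma$ are at most $nV$. For small $\eta$ it follows that $\sigma_\gamma\le\eta^{-1/2}$ everywhere. This proves the claim.

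\emph{Step 4: the contradiction.} The set $M$ is $\eta$-dense, and $\sum_{i=0}^nV(g^i)\le n^2V$. So there is $x\in M$ such that $\nu_{g^i}([x-\sqrt\eta,x+\sqrt\eta])\le1$ for $0\le i\le n$. Put $I=[x-\sqrt\eta/2,x+\sqrt\eta/2]$. Apply \eqref{e.sigma} to $g^i$ on $I$ and to $g^{-i}$ on $g^i(I)$; in both cases $\nu\le1$. We find that $g^i$ is $C$-bi-Lipschitz for $d$ on $I$. The interval $I$ contains the $d$-ball of radius $1/(2\sqrt\eta)$ about $x$. Consequently, on the ball of half that radius, $c_i=g^{-i}cg^i$ moves each point to the right by a $d$-distance between $1/C$ and $C$.

Put $\beta_i=g^{-i}\beta g^i$. Since $g^{-1}fg=fc$, we have $\beta_1=(fc)^q-p\ge\beta c$. Conjugating gives $\beta_{i+1}\ge\beta_ic_i$. Therefore
\[
\beta_n(x)\ge\beta(z),\qquad\text{where } z=c_0c_1\cdots c_{n-1}(x)\in M .
\]
The point $z$ lies to the right of $x$, and $d(x,z)\ge n/C$. By \eqref{e.beta} we have $d(z,\beta(z))\le C$. By \eqref{e.beta} at $g^n(x)$ and the bi-Lipschitz bound, $d(x,\beta_n(x))\le C$. These inequalities are incompatible when $n$ is large.
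\end{proof}

\subsection{Tubes}

Put $A=\max\{4V,2C_0V\}$. The following notion is modeled on the collars of short geodesics in hyperbolic surfaces.

\begin{defin}
An \emph{$L$-tube} is a bounded component $T$ of $\{B\ne\id\}$, for some $B\in\cG_M$, such that $T$ meets $M$, $\nu_B(T)\le L$, and
\[
|B^{\pm1}(z)-z|\le e^L\eta\,\mathrm{dist}(z,\partial T)\qquad(z\in T).
\]
A \emph{tube} is a $5A$-tube.
\end{defin}

The endpoints of $T$ are in $M$. Replacing $B$ by the identity outside $T+\Z$, we may assume $|\log DB|\le L$. By Lemma \ref{l.fix}, if $c$ is the commutator of two generators, each point of $M$ moved by $c$ lies in an $A$-tube. If $T$ is an $L$-tube, $h\in\cG_M$ and $\nu_h(T)\le A$, then $hBh^{-1}$ shows that $h(T)$ is an $(L+2A)$-tube.

For $S'\subset S\cup\{g\}$, let $F(S')$ be the set of points of $M$ with finite $S'$-orbit. If it is non-empty, $\tau$ is a homomorphism on the group generated by $S'$ and the integer translations, and $F(S')$ is the set of points of $M$ fixed by its kernel. So $F(S')$ is closed.

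\begin{lem}\label{l.tube}
Let $T$ be a tube and $S'\subset S\cup\{g\}$.
\begin{enumerate}
\item If $G\in\cG_M$ and $|\log DG|\le5A$, then $G(T)=T$ or $G(T)\cap T=\emptyset$.
\item For each finite $S'$-orbit in $M$, $T$ lies in two adjacent cells of its ruler.
\item Any other tube is disjoint from $T$, or nested with it.
\item If $T$ meets $F(S')$, then both endpoints of $T$ lie in $F(S')$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Otherwise $G$ or $G^{-1}$ sends an endpoint of $T$ into $T$. Apply Lemma \ref{l.dum} to it and to $B$ or $B^{-1}$, with $L=5A$ and $\kappa=e^{5A}\eta$. If $2e^{30A}\eta<1$, we get an interval on which $\ell=0$, a contradiction.

(2) By (1), $t_1(T)$ is disjoint from $T$. So $T$ contains at most one mark.

(3) Otherwise each of two tubes $T$, $T'$ contains an endpoint of the other. The map $B'$ of $T'$ then fixes a point of $T$ and moves an endpoint of $T$. This contradicts (1).

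(4) Take the ruler of a finite orbit with a mark in $T$. For $s\in S'$ and $k\in\Z$, the map $G=t_{k+n(s)}^{-1}\,s\,t_k$ fixes all marks and has variation at most $3A$ on each cell. By (1), $G(T)=T$. So for each endpoint $a$ of $T$ we have $s(t_k(a))=t_{k+n(s)}(a)$, and the orbit of $a$ is finite.
\end{proof}

\subsection{The new necklace}

\begin{proof}[Proof of Proposition \ref{p.group}]
Write $\tau(g)=p/q$ in lowest terms, and put $\beta=g^q-p$. The sets $F=F(S)$ and $F'=F(\{g\})$ are non-empty, and $F'$ is the set of fixed points of $\beta$ in $M$.

\emph{Claim.} If $x\in F$ lies in no tube, then the $S$-orbits $O_j$ of $g^j(x)$ are finite for $0\le j\le q$, and $g(O_j)=O_{j+1}$ for $j<q$.

Suppose that $j<q$ and that $O_j$ is finite, and take its ruler. Suppose that a point $t_k(g^j(x))$ of $O_j$ is moved by $[g,s]$ for some $s\in S$. It then lies in an $A$-tube $T$. By Lemma \ref{l.tube}(2), $t_k^{-1}(T)$ is a $3A$-tube. By the same statement, this tube lies in two cells of a periodic orbit of $g$, and on these $g^{-j}$ has variation at most $2V$. So $g^{-j}t_k^{-1}(T)$ is a tube containing $x$, a contradiction. Hence $gs=sg$ on $O_j$ for all $s\in S$, and $g(O_j)$ is a finite $S$-orbit. This proves the claim.

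Next we show that $F\cap F'\ne\emptyset$. Otherwise $F$ meets a component $(a,b)$ of $\{\beta\ne\id\}$, say with $\beta>\id$ on it. Then $b\in F'$, so $b\notin F$, and $F\cap(a,b)$ has a largest point $x$. If $x$ lies in no tube, the claim gives $\beta(x)\in F$, which is impossible. So $x$ lies in a tube $T$. Its right endpoint belongs to $F$ by Lemma \ref{l.tube}(4), so it is larger than $b$. Then $b\in T$, and this endpoint also belongs to $F'$, a contradiction.

Finally, take $x\in F\cap F'$. If $x$ lies in some tube, the tubes containing it are nested and have length at most $1$. We then replace $x$ by the left endpoint $x^*$ of their union. By Lemma \ref{l.tube}(4) and closedness, $x^*\in F\cap F'$. A tube containing $x^*$ would contain the left endpoint of a tube around $x$. By Lemma \ref{l.tube}(3) it would contain $x$, contradicting the definition of $x^*$. So we may assume that $x$ lies in no tube. By the claim and $\beta(x)=x$, the set $O_0\cup\dots\cup O_{q-1}$ is finite modulo $1$ and invariant under $S\cup\{g\}$.
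\end{proof}

\section{Amalgamation for semigroups}

We prove Proposition \ref{p.semi}. All implied constants are absolute. Take rulers for $S_1$ and $S_2$, of orders $N_1$ and $N_2$, and denote their maps by $a_k$ and $b_j$. The elements of the two \emph{alphabets} $S_1\cup\{a_k\}$ and $S_2\cup\{b_j\}$ are called \emph{letters}. The \emph{value} of a product of letters is the sum of their translation numbers. A product of value zero in one alphabet maps each block of the corresponding necklace into itself.

\subsection{Comparing the rulers}

\begin{lem}\label{l.flat}
After a conjugation in $\cP$, and possibly an exchange of $S_1$ and $S_2$, the second ruler has cells of constant length $\delta=1/N_2$, and every letter $w$ satisfies $|\log Dw|=O(\varepsilon)$ and $\nu_w(I)=O(\varepsilon)$ for all intervals with $|I|\le\delta$.
\end{lem}

\begin{proof}
\emph{Step 1: one ruler is finer.} Every cell contains a gap. Pulling gaps back by the maps of the $m$-th ruler, we see that all its cells have porosity $e^{O(\varepsilon)}\pi_m$, for some $\pi_m>0$. We may assume $\pi_2\ge\pi_1$. Let $r_m(x)$ be the length of the cell of the $m$-th ruler containing $x$. We claim that $r_2\le2r_1$.

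On a longest gap of $M$ we have $r_2/r_1\le e^{O(\varepsilon)}$, and the step function $\log(r_2/r_1)$ has jumps $O(\varepsilon)$. If the claim fails, then $2<r_2(x)/r_1(x)\le3$ for some $x$. The cell of the second ruler at $x$ contains a gap of length at least $2e^{-O(\varepsilon)}\pi_1r_1(x)$. But it meets only a bounded number of cells of the first ruler, whose gaps have length at most $e^{O(\varepsilon)}\pi_1r_1(x)$. This is a contradiction.

From now on, ``cell'' refers to the second ruler. Each cell meets a bounded number of cells of the first ruler. So every letter has variation $O(\varepsilon)$ on each cell.

\emph{Step 2: approximate inverses.} For a letter $w$, let $\bar w$ be the ruler map of opposite value in the same alphabet. Then $\bar ww$ has a fixed point in each block of the corresponding necklace, and variation $O(\varepsilon)$ between consecutive marks of that necklace. Hence $|\log D(\bar ww)|=O(\varepsilon)$, and $\bar ww$ has variation $O(\varepsilon)$ on each cell. By Lemma \ref{l.short} with $G=b_{\pm1}$, each component of $\{\bar ww\ne\id\}$ lies in two adjacent cells.

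Now conjugate all maps, and $M$, by the homeomorphism which is affine on each cell and sends the marks onto $\delta\Z$. The logarithm of its derivative jumps by $O(\varepsilon)$ at each mark. So in the new coordinate we have
\begin{equation}\label{e.new}
|\log D(\bar ww)|=O(\varepsilon),\qquad \nu_w(I)=O(\varepsilon)\bigl(1+|I|/\delta+|w(I)|/\delta\bigr)
\end{equation}
for each letter $w$ and interval $I$. The longest gap of every cell has length $e^{O(\varepsilon)}\pi_2\delta$.

\emph{Step 3: letters cannot contract.} Suppose $1/2\le Dw(x)\le1$. Let $Y$ be the cell containing $w(x)$, and put $I=w^{-1}(Y)\cap[x-3\delta,x+3\delta]$. By \eqref{e.new}, $Dw=e^{O(\varepsilon)}Dw(x)$ on $I$. So $|I|<3\delta$, and therefore $I=w^{-1}(Y)$. The longest gap of $Y$ pulls back to an interval in $\R\setminus M$ of length $e^{O(\varepsilon)}\pi_2\delta/Dw(x)$. It follows that $Dw(x)\ge e^{-O(\varepsilon)}$.

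Since $Dw\ge1$ somewhere and $\log Dw$ has jumps $O(\varepsilon)$, this lower bound holds everywhere. It holds for $\bar w$ too, so the first part of \eqref{e.new} gives $Dw\le e^{O(\varepsilon)}$. The second part now gives the bound on $\nu_w$.
\end{proof}

\subsection{Signs of words}

We use the coordinate of Lemma \ref{l.flat}. A product of at most $20$ letters is called \emph{short}. We fix $\varepsilon$ so small that every short $w$ satisfies $|Dw-1|\le10^{-3}$, and $\nu_w(I)\le1$ whenever $|I|\le2\delta$. The \emph{sign} of $w$ is $+$ if $w>\id$, $-$ if $w<\id$, and $0$ otherwise. In the last case $w$ has a fixed point, and we call it \emph{neutral}.

If $w$ is short and neutral, the components of $\{w\ne\id\}$ have length at most $2\delta$, by Lemma \ref{l.short} with $G=b_{\pm1}$. So Lemma \ref{l.common} applies, with $L=1$, to every family of short neutral products.

\begin{lem}\label{l.sign}
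If $u,v$ are short and $v$ is neutral, then $vu$ has the same sign as $u$.
\end{lem}

\begin{proof}
If $u$ is neutral, then $u$ and $v$ have a common compact invariant interval by Lemma \ref{l.common}, so $vu$ is neutral. Suppose that $u>\id$ but $vu(x)\le x$. Then $[x,u(x)]$ lies in a component $(a,b)$ of $\{v<\id\}$, and $u(a)<u(x)<b$. This contradicts Lemma \ref{l.short}. The case $u<\id$ is symmetric.
\end{proof}

\begin{lem}\label{l.zero}
Every product of at most five letters with value zero is neutral.
\end{lem}

\begin{proof}
All products in this proof are short. The sign is invariant under cyclic permutation. So, by Lemma \ref{l.sign}, a neutral factor can be inserted or deleted anywhere without changing the sign. Also, a product of two factors of equal sign has that sign.

If $\bar vv$ and $\bar vv'$ are both neutral, we may replace a factor $v$ by $v'$, by passing through $v\bar vv'$. In particular, a factor written in one alphabet may be replaced by any other of the same value in that alphabet.

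Fix $j$ and put $c_k=a_{-k}b_{-j}a_kb_j$. Then $c_{k+1}$ has the sign of
\[
a_{-k}\,a_{-1}\,b_{-j}\,a_1\,(b_jb_{-j})\,a_k\,b_j ,
\]
hence that of $c_1\cdot(b_{-j}a_kb_ja_{-k})$. The second factor has the sign of $c_k$. By induction, all $c_k$ with $k\ge1$ have the sign of $c_1$. But $c_{N_1}=b_{-j}b_j$ is neutral, and $c_{k+N_1}=c_k$. So every $c_k$ is neutral. Taking $\bar v=a_{-k}b_{-j}$, we see that $a_kb_j$ and $b_ja_k$ may replace each other.

Our product therefore has the sign of some $a_kb_j$ with $k/N_1+j/N_2=0$. By the same rules, $a_{(n+1)k}b_{(n+1)j}$ has the sign of $(a_kb_j)(a_{nk}b_{nj})$. So all $a_{nk}b_{nj}$ with $n\ge1$ have the same sign. For $n=N_1N_2$ this map is the identity.
\end{proof}

\subsection{The new necklace}

\begin{proof}[Proof of Proposition \ref{p.semi}]
By Lemmas \ref{l.common} and \ref{l.zero}, there is a block $K$ which is mapped into itself by every product of at most five letters with value zero. For each $r\in\frac1{N_1}\Z+\frac1{N_2}\Z$ choose $u_r=a_kb_j$ of value $r$, in such a way that $u_{r+1}=u_r+1$. Let $K_r$ be the block containing $u_r(K)$.

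Take $s\in S_1\cup S_2$, and put $r'=r+\tau(s)$, $v=su_r$, $v'=u_{r'}$ and $\bar v=u_{-r'}$. The compact interval $X=\bar v^{-1}(K)$ contains $v(K)$ and $v'(K)$. So it meets $M$, and it is invariant under the neutral maps $v\bar v$ and $v'\bar v$. By Lemma \ref{l.common}(2) they have a common invariant interval $Y\subset X\cap M$. Since
\[
v\bar v(Y)\subset Y\cap v(K),\qquad v'\bar v(Y)\subset Y\cap v'(K),
\]
the sets $v(K)$ and $v'(K)$ lie in the same block. This means that $s(K_r)\subset K_{r+\tau(s)}$. By Lemma \ref{l.recog}, the blocks $K_r$ form a necklace.
\end{proof}

\section{Groups: The minimal case}

\begin{proof}[Proof of Theorem \ref{t.group}(2)]
There is no finite orbit, so the action is minimal by part (1). Suppose that a point $x_0$ satisfies $D\gamma(x_0)\le1$ for all $\gamma\in\Gamma$, and put
\[
\ell(x)=\inf_{\gamma\in\Gamma}1/D\gamma(x)\in[0,1].
\]
This function is upper semicontinuous and satisfies $\ell(\gamma(x))=D\gamma(x)\ell(x)$. So it is positive on the dense orbit of $x_0$.

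We regard it as the length of infinitesimal gaps. Precisely, put $M=\R$. Let $\cG_M$ now be the group of maps in $\cP$ which satisfy the last identity for both one-sided derivatives. A gap is a point $z$ with $\ell(z)>0$, and its length is $\ell(z)$. Put $\pi(\Delta)=\sup_\Delta\ell/|\Delta|$, and let a necklace mean a finite orbit. The estimate \eqref{e.dist} holds for such gaps $J$ and for $f\in\cG_M$. Hence Lemmas \ref{l.transport} and \ref{l.dum} hold in $\cG_M$ with the same proofs, the conclusion of the latter being that $\ell=0$ on $(a,c]$.

We first show that every $f\in S$ has rational translation number. By H\"older's theorem, a group acting freely on the circle preserves a probability measure (see \cite[Section 2.2]{N2}). So some element of $\Gamma$ has a lift $B$ with a fixed point $e$ and with $B>\id$ on an interval $[x,e)$. Put $\Delta=[x,B(x))$. For $z\in B^n(\Delta)$ we have $\ell(z)\le\exp(V(B))\pi(\Delta)|B^n(\Delta)|$ and $|B^n(\Delta)|\le\exp(V(B))(e-z)$. Thus $\ell(z)/(e-z)$ is bounded on $[x,e)$.

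Suppose $\tau(f)$ is irrational, so that $f$ is conjugate to a rotation. Let $q$ be the denominator of a convergent of $\tau(f)$. Among the points $f^j(x_0)$ with $0\le j<q$, let $z=f^j(x_0)$ be the nearest one strictly to the left of $e$ on the circle. The arc $I=f^{-j}([z,e])$ has invariant measure at most $2/q$, and its first $q$ iterates cover each point at most four times. Hence $\ell(z)/(e-z)\ge\exp(-4V)\ell(x_0)/|I|$. This tends to infinity with $q$, a contradiction.

Now Section \ref{s.group} applies with the above conventions. Indeed, the rulers of finite orbits are piecewise in $\Gamma$, so they lie in $\cG_M$. Denjoy's theorem was used only for the rationality just proved. That $M$ is nowhere dense was used only to know that $\ell$ vanishes on no interval, in Step 1 of Lemma \ref{l.fix} and in Lemma \ref{l.tube}(1). The number $\theta$ is finite because $\ell\le1$. In Step 2 of Lemma \ref{l.fix}, if the gap $J$ is the point $a$ itself, we replace it by its image under $c$ (under $c^{-1}$ in the symmetric case). Adding the generators one at a time, we obtain a finite orbit, a contradiction. So every point is expanded by some element of $\Gamma$.

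By compactness there are $\delta>0$, $\lambda>1$ and finitely many elements of $\Gamma$ such that every interval shorter than $\delta$ is expanded by a factor larger than $\lambda$ by one of them. By minimality there are finitely many elements such that the images of any open interval of length $\delta/2$ under them cover the circle. After a $C^1$-small perturbation of $S$ the first property persists, and the second holds for intervals of length $\delta$. Together they imply minimality. Finally, a minimal group of $C^{1+\alpha}$ circle diffeomorphisms ($\alpha>0$) which expands every point is Lebesgue ergodic, by a theorem of Sullivan (see \cite{N1} and \cite[Section 1.1]{DKN}).
\end{proof}

\end{document}
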